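\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Critical blow-up and local limits in higher rank]{Critical blow-up and the failure of the local limit conjecture for higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X=(\mathbb H^2)^d$ with $d\geq5$, let $\Gamma$ be a torsion-free cocompact lattice of $SL_2(\R)^d$ defined by a quaternion algebra, and let $5\leq k\leq d$ be an integer.

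We construct a finitely supported symmetric random walk on $\Gamma$ whose return probabilities are comparable to $\rho^nn^{-k/2}$. This disproves the conjecture that cocompact lattices share the local limit exponent of the ambient semisimple group, which here is $3d/2$.

We also construct a $\Gamma$-invariant metric on $\X$, conformal to the symmetric one, whose heat kernel decays like $t^{-k/2}\e^{-\lambda_0t}$. For this metric and every $\sigma\in(0,1]$, the equation
\[
\partial_tu+\Delta^\sigma u=\e^{\beta t}u^{\gamma}
\]
at the critical exponent $\gamma=1+\beta/\lambda_0^\sigma$ has positive global solutions if and only if $\beta>2\lambda_0^\sigma/k$. The Poincar\'e inequality at the bottom of the spectrum fails in its whole range. The proofs rest on a multiscale analysis of the Green function, driven by an arithmetic transversality property of periodic flats.
\end{abstract}

\maketitle
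\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since the work of Fujita~\cite{Fuj} on $\R^n$, a basic question about semilinear heat equations has been for which powers small data produce global solutions. Suppose that the nonnegative Laplace--Beltrami operator $\Delta$ of a manifold has bottom of the spectrum $\lambda_0>0$. The natural form of the problem is then
\begin{equation}\label{heat}
\partial_tu+\Delta^\sigma u=\e^{\beta t}u^\gamma,\qquad u(0,\cdot)=f\geq0,
\end{equation}
with $\beta>0$, $\sigma\in(0,1]$ and $\gamma>1$, and the threshold is $\gamma^*=1+\beta/\lambda_0^\sigma$. The delicate case is $\gamma=\gamma^*$. On real hyperbolic spaces it admits global solutions for every $\beta$. This is due to Bandle, Pozio and Tesei~\cite{BPT} and Wang and Yin~\cite{WY} for $\sigma=1$, and to Bruno and Papageorgiou~\cite{BP} for $\sigma<1$. The latter proof goes through the Poincar\'e inequality
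\begin{equation}\label{poincare}
\|\Delta^{\sigma/2}\phi\|_2^2-\lambda_0^\sigma\|\phi\|_2^2\geq c\|\phi\|_q^2,\qquad \phi\in\mathcal C_c^\infty,
\end{equation}
for $q>2$ up to the Sobolev exponent, and through the construction of bounded positive solutions of
\begin{equation}\label{elliptic}
\Delta^\sigma v-\lambda_0^\sigma v=v^\gamma .
\end{equation}

On a symmetric space of non-compact type and arbitrary rank, the kernel $P_t^\sigma$ of $\e^{-t\Delta^\sigma}$ has size $t^{-\nu/2}\e^{-\lambda_0^\sigma t}$ for large $t$, where $\nu$ is the pseudo-dimension; see~\cite{AJ,CGM}. It is shown in~\cite[Section 10]{BP} that~\eqref{poincare} holds on all such spaces, and that the critical case is global when $\beta>2\lambda_0^\sigma/\nu$. Much less is known on other manifolds, where the available criteria require heat kernel estimates as an input; see for instance~\cite{MP}.

\smallskip

The first manifolds to examine are the \emph{periodic} ones, that is, symmetric spaces endowed with a metric which is invariant only under a cocompact lattice. Such a metric is bi-Lipschitz to the symmetric one, and one may expect the exponent $\nu/2$ to survive. Ledrappier and Lim~\cite{LL} proved that it does for negatively curved metrics, where it equals $3/2$.

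The discrete form of this question is a well-known problem on random walks. Bougerol~\cite{Bou} proved that absolutely continuous walks on a semisimple Lie group return near the identity with probability asymptotic to $C\rho^nn^{-\nu/2}$. It has been conjectured that walks on cocompact lattices have the same exponent; see the introduction of~\cite{Gou}. For finitely supported symmetric walks this was proved by Gou\"ezel and Lalley~\cite{GL} for Fuchsian groups, and by Gou\"ezel~\cite{Gou} for all hyperbolic groups, hence in rank one. To our knowledge, the conjecture had remained open for irreducible lattices of higher rank.

\smallskip

In this paper we show that both expectations are wrong in higher rank. From now on
\[
\X=(\mathbb H^2)^d,\qquad d\geq5,
\]
so that $\nu=3d$, and $\Gamma$ is any of the irreducible cocompact lattices of $SL_2(\R)^d$ described in Section~\ref{sec2}. Our first result determines the critical Fujita case for a periodic metric.

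\begin{maintheorem}\label{thmA}
Suppose $k$ is an integer with $5\leq k\leq d$. There is a smooth $\Gamma$-invariant metric on $\X$, conformal to the symmetric one, with $\lambda_0>0$ and with the following property. For all $\sigma\in(0,1]$, $\beta>0$ and $\gamma=\gamma^*$:
\begin{itemize}
\item if $\beta\leq\frac2k\lambda_0^\sigma$, then~\eqref{heat} has no global mild solution for any nontrivial bounded $f\geq0$;
\item if $\beta>\frac2k\lambda_0^\sigma$, then~\eqref{heat} has a global mild solution whenever $f\geq0$ is small in $L^1\cap L^\infty$.
\end{itemize}
\end{maintheorem}

Since $k<\nu$, blow-up occurs for values of $\beta/\lambda_0^\sigma$ at which the symmetric metric has global solutions. The other ingredients of the symmetric theory break down as well.

\begin{maintheorem}\label{thmB}
For the metric of Theorem~\ref{thmA} and all $\sigma\in(0,1]$ the following holds.
\begin{itemize}
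\item[(i)] $\sup_{x,y}P_t^\sigma(x,y)\asymp t^{-k/2}\e^{-\lambda_0^\sigma t}$ for $t\geq1$.
\item[(ii)] The inequality~\eqref{poincare} fails for all $2<q<\frac{2k}{k-2}$.
\item[(iii)] If $1<\gamma<\frac k{k-2}$, then~\eqref{elliptic} has no nontrivial bounded nonnegative solution.
\end{itemize}
\end{maintheorem}

As $\X$ has dimension $2d$, the ranges in (ii) and (iii) contain the whole Sobolev ranges $2<q\leq\frac{2d}{d-\sigma}$ and $1<\gamma\leq\frac{d+\sigma}{d-\sigma}$. Both theorems come from the analysis behind our main result, which disproves the local limit conjecture.

\begin{maintheorem}\label{thmC}
Suppose $k$ is an integer with $5\leq k\leq d$. There is a finitely supported symmetric probability measure $\mu$ on $\Gamma$, whose support generates $\Gamma$ and contains the identity $e$, such that
\[
\mu^{*n}(e)\asymp\rho^n\,n^{-k/2},\qquad n\geq1,
\]
where $\rho$ is the spectral radius of $\mu$.
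\end{maintheorem}

Thus the exponent differs from $\nu/2=3d/2$, and for $d\geq6$ it is not even determined by $\Gamma$.

\smallskip

Let us comment on the method. The walk of Theorem~\ref{thmC} mostly moves along a subgroup $H\cong\mathbb Z^k$, the stabilizer of a periodic flat. We show that the bottom of the spectrum is then governed by a single coset of $H$. This mechanism was discovered by Cartwright~\cite{Car} for free products of $\mathbb Z^k$, $k\geq5$. It has been studied further for free products~\cite{CG} and for relatively hyperbolic groups~\cite{Dus}. In those groups the cosets are arranged in a tree-like way, which yields exact or approximate functional equations for the Green function. An irreducible lattice of higher rank has no such structure.

Our substitute is arithmetic. By the product formula, two distinct translates of the flat diverge \emph{in every factor} of $\X$. Consequently, the interaction between cosets at scale $R$ is of order about $R^{-k/2}$, whereas the energy of a function spread over that scale is $R^{-2}$. For $k\geq5$ the interaction is therefore irrelevant in the sense of the renormalization group (cf.~\cite{BK}), and we sum it by induction on scales. The self-consistency of the estimates is obtained by a continuity argument of the kind used in the lace expansion~\cite{Sla}. To pass to manifolds we use an exact discretization, based on the splitting technique of Nummelin~\cite{Num} and in the spirit of Lyons and Sullivan~\cite{LS}.

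\subsection*{Structure of the paper}
Section~\ref{sec2} introduces the lattices and the norms we work with. In Section~\ref{sec3} we prove the decoupling estimate for cosets, and in Section~\ref{sec4} we deduce the Green function estimates on which everything else depends. Theorem~\ref{thmC} is proved in Section~\ref{sec5}. The metric is constructed in Section~\ref{sec6}, and Theorems~\ref{thmB} and~\ref{thmA} are proved in Sections~\ref{sec7} and~\ref{sec8}. Section~\ref{sec9} discusses other lattices.

\section{Preliminaries: lattices and convolution norms}\label{sec2}

We write $f\lesssim g$ if $f\leq Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

\subsection{The lattice and its periodic flats}
Let $F$ be a totally real number field of degree $d$. Let $\mathsf Q$ be a quaternion division algebra over $F$ which splits at all real places, for instance one ramified at exactly two finite places. Let $\mathcal O$ be an $\mathcal O_F$-order of $\mathsf Q$, and let $\Gamma$ be any torsion-free subgroup of finite index in the group of elements of $\mathcal O$ of reduced norm one. Through the identification $\mathsf Q\otimes_{\mathbb Q}\R=M_2(\R)^d$, the group $\Gamma$ is an irreducible cocompact lattice of $SL_2(\R)^d$, see~\cite[Chapter IV]{Vig}. It acts freely on $\X$. We write $g=(g^{(1)},\dots,g^{(d)})$ and
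\[
|g|=\max_i\log\|g^{(i)}\|.
\]
This length is nonnegative, symmetric and subadditive, and its balls in $\Gamma$ are finite.

Fix $k$ with $5\leq k\leq d$. The trace zero elements of $\mathsf Q$ are dense in $\mathfrak{sl}_2(\R)^d$. Hence there is $\omega\in\mathcal O$ of trace zero with $\det\omega^{(i)}<0$ for $i\leq k$ and $\det\omega^{(i)}>0$ for $i>k$. After a conjugation, $\omega^{(i)}$ is diagonal for $i\leq k$ and antisymmetric for $i>k$. Set
\[
H=\Gamma\cap F(\omega),\qquad \tau_i(x)=\log\big|x^{(i)}\cdot\sqrt{-1}\big|\quad(x\in\Gamma,\ 1\leq i\leq k),
\]
where $SL_2(\R)$ acts on the upper half-plane, and let $\tau=(\tau_1,\dots,\tau_k)$.

\begin{lemma}\label{lem:flat}
The following holds.
\begin{itemize}
\item[(i)] If $h\in H$ and $x\in\Gamma$, then $\tau(hx)=\tau(h)+\tau(x)$ and $|h|=\frac12\max_i|\tau_i(h)|$. Moreover, $\tau$ maps $H$ isomorphically onto a lattice of $\R^k$.
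\item[(ii)] If $g\in\Gamma\setminus H$ and $x\in\Gamma$, then for every $i\leq k$
\[
\min\big(|\tau_i(x)|,|\tau_i(gx)|\big)\lesssim1+|g|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $h\in H$, the matrix $h^{(i)}$ is diagonal if $i\leq k$ and a rotation if $i>k$. This gives the two identities in (i). Hence $\tau|_H$ is a homomorphism with discrete image and with finite, thus trivial, kernel. The field $F(\omega)$ has $2k$ real and $d-k$ complex places, and $H$ has finite index in its group of units of relative norm one. By Dirichlet's theorem, the rank of $H$ is $(d+k-1)-(d-1)=k$.

To prove (ii), write $g=g_++g_-$ with $g_\pm=\frac12(g\pm\omega g\omega^{-1})$. For $i\leq k$, the matrices $g_+^{(i)}$ and $g_-^{(i)}$ are the diagonal and the antidiagonal part of $g^{(i)}$. We have $g_-\neq0$ because $g\notin H$. We also have $g_+\neq0$, since otherwise $g$ would have trace zero and hence order four.

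Now $2\omega^2g_\pm$ are nonzero elements of $\mathcal O$, and $\mathsf Q$ is a division algebra. Their reduced norms are therefore nonzero algebraic integers, whence
\[
\prod_{i=1}^d|\det g_\pm^{(i)}|\gtrsim1 .
\]
Every factor is $\lesssim\e^{2|g|}$, so every factor is $\gtrsim\e^{-2(d-1)|g|}$. It follows that for $i\leq k$ all four entries of $g^{(i)}$ have modulus between $c\,\e^{-(2d-1)|g|}$ and $\e^{|g|}$.

Let $\zeta=x^{(i)}\cdot\sqrt{-1}$, and suppose $|\log|\zeta||\geq C(1+|g|)$ with $C$ large. Then $|g^{(i)}\cdot\zeta|$ is within a factor $3$ of the modulus of the ratio of the two entries in one column of $g^{(i)}$. Hence $|\tau_i(gx)|\lesssim1+|g|$.
\end{proof}

\subsection{Convolution norms}
From here to the end of Section~\ref{sec5}, products and powers of functions on $\Gamma$ are convolutions. The only exception is multiplication by the weights
\[
w_R(g)=(1+|g|/R)^\alpha,\qquad R\geq1,\qquad\alpha=\tfrac94,
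\]
which is denoted by a dot. Notice that $2<\alpha<k/2$.

We write $|f|_p$ for the $\ell^p$ norm of $f$, $\|f\|$ for the norm of left convolution by $f$ on $\ell^2(\Gamma)$, and $\check f(g)=f(g^{-1})$. For $f\geq0$ we put
\[
N_R(f)=\|w_R\cdot f\|.
\]
On nonnegative functions, $\|\cdot\|$ and $N_R$ are monotone and submultiplicative, and $N_R$ decreases as $R$ grows. We have $|f|_2\leq\|f\|=\|\check f\|\leq|f|_1$. Since $H$ is abelian, compressing to $\ell^2(H)$ gives
\begin{equation}\label{restrict}
\sum_{h\in H}f(h)\leq\|f\|,\qquad f\geq0.
\end{equation}

\subsection{Random walks on $H$}
Fix a basis $\xi_1,\dots,\xi_k$ of $H$. Given $c_1>0$, let $\pi_t$ be the law at time $t$ of the continuous-time walk on $H$ which jumps by each $\xi_i^{\pm1}$ at rate $c_1$. For every $\Lambda>0$ and $t\geq1/4$ one has the classical estimates (see e.g.~\cite[Chapter 2]{LaLi})
\begin{equation}\label{gauss}
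\pi_t(h)\lesssim t^{-k/2}\e^{-\Lambda|h|/\sqrt t},\qquad\quad \pi_t(h)\gtrsim t^{-k/2}\quad\text{if }|h|\leq\Lambda\sqrt t,
\end{equation}
with constants depending on $c_1$ and $\Lambda$.

Let $X_t$ be a compound Poisson process on $H$ with symmetric jump measure $q$, where $|w_1\cdot q|_1\leq C$. Rosenthal's inequality gives $\mathbb E|X_t|^\alpha\lesssim t^{\alpha/2}+t$, whence
\begin{equation}\label{moment}
\mathbb E\,w_R(X_t)\lesssim1,\qquad0\leq t\leq R^2,\quad R\geq1.
\end{equation}
This applies in particular to $\pi_t$.

Finally, we record an elementary fact which will be used twice.

\begin{lemma}\label{lem:spec}
Suppose $T\geq0$ is self-adjoint, $s>0$, and $\langle(T+s)^{-1}f,f\rangle\geq cs^{-1}\|f\|^2$. Then $\|\one_{[0,2s/c]}(T)f\|^2\geq\frac c2\|f\|^2$.
\end{lemma}

\begin{proof}
For $E\geq0$ we have $(E+s)^{-1}\leq s^{-1}\one_{[0,2s/c]}(E)+c/(2s)$.
\end{proof}

\section{Decoupling of flats}\label{sec3}

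The next estimate is the only point at which Lemma~\ref{lem:flat}(ii) is used.

\begin{proposition}\label{prop:dec}
Suppose $1\leq r\leq R$ and $R^2/4\leq t\leq R^2/2$. If $f\geq0$ vanishes on $H$, then
\[
N_R(\pi_tf\pi_t)\leq C(r/R)^\alpha N_r(f),
\]
where $C$ is independent of $r$, $R$, $t$ and $f$.
\end{proposition}

\begin{proof}
Let $\varpi=w_R\cdot\pi_t$. By~\eqref{gauss}, $\varpi(h)\lesssim R^{-k}\e^{-|h|/R}$ and $|\varpi|_1\lesssim1$. We first show that if $1\leq r'\leq R$ and $f'\geq0$ is supported in $\{g\notin H\colon|g|\leq r'\}$, then
\begin{equation}\label{local}
\|\varpi f'\varpi\|\lesssim(r'/R)^{k/2}\|f'\|.
\end{equation}

For $J\subseteq\{1,\dots,k\}$, let $\chi_J$ be the indicator function of the set
\[
\{x\in\Gamma\colon|\tau_i(x)|\leq Cr'\text{ for all }i\in J\}.
\]
If $C$ is large enough, Lemma~\ref{lem:flat}(ii) shows that the kernel of convolution by $f'$ satisfies
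\[
f'(yx^{-1})\leq\sum_J\chi_J(y)\,f'(yx^{-1})\,\chi_{J^c}(x).
\]
Consider the operator with kernel $\varpi(yx^{-1})\chi_J(x)$. Its column sums are $\lesssim1$. By Lemma~\ref{lem:flat}(i), each of its row sums is a sum of $\varpi$ over the lattice points of a slab whose width is $2Cr'$ in $|J|$ coordinate directions. The row sums are therefore $\lesssim(r'/R)^{|J|}$. By the Schur test, this operator and its adjoint have norm $\lesssim(r'/R)^{|J|/2}$. Since $|J|+|J^c|=k$, we obtain~\eqref{local}.

Now let $f_0$ be the restriction of $f$ to $\{|g|\leq r\}$. For $l\geq1$ with $2^lr\leq R$, let $f_l$ be its restriction to $\{2^{l-1}r<|g|\leq2^lr\}$. Let $f_\infty$ be the remainder, which is supported in $\{|g|>R/2\}$. Then
\[
\|w_R\cdot f_l\|\lesssim2^{-l\alpha}N_r(f),\qquad\|w_R\cdot f_\infty\|\leq(3r/R)^\alpha N_r(f).
\]
Since $w_R\cdot(\pi_tf\pi_t)\leq\varpi(w_R\cdot f)\varpi$, estimate~\eqref{local} yields
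\[
N_R(\pi_tf\pi_t)\lesssim\Big[\sum_{2^lr\leq R}(2^lr/R)^{k/2}2^{-l\alpha}+(r/R)^\alpha\Big]N_r(f)\lesssim(r/R)^\alpha N_r(f),
\]
because $\alpha<k/2$.
\end{proof}

\section{Green function estimates}\label{sec4}

The goal of this section is the following theorem. The function $\mu$ in it need not be a probability measure.

\begin{theorem}\label{thm:green}
Suppose $c_0,C_0>0$. There exists $\kappa\in(0,1]$ with the following property. Let $\mu\geq0$ be a symmetric function on $\Gamma$ such that
\begin{equation}\label{hyp}
\min_i\mu(\xi_i)\geq c_0,\qquad\sum_Hw_1\cdot\mu\leq C_0,\qquad\sum_{\Gamma\setminus H}w_1\cdot\mu\leq\kappa,\qquad\|\mu\|<1.
\end{equation}
Put $s=1-\|\mu\|$ and $G=\sum_{n\geq0}\mu^n$. Then, for every $\Lambda>0$,
\begin{equation}\label{green}
G^k(e)\lesssim s^{-k/2},\qquad\quad G(h)\gtrsim s^{k/2-1}\quad\text{if }h\in H,\ |h|\leq\Lambda s^{-1/2}.
\end{equation}
The constants depend on $\mu$ only through $c_0$ and $C_0$.
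\end{theorem}

Set $z_0=\frac1{2(C_0+1)}$ and $c_1=z_0c_0$, and use this rate to define $\pi_t$. The proof will also be run for $z\mu$ with $z_0\leq z\leq1$. For this reason, in Subsections~\ref{sub41} and~\ref{sub42} we assume~\eqref{hyp} only with $c_1$ in place of $c_0$. We denote by $\mu'$ the restriction of $\mu$ to $\Gamma\setminus H$.

\subsection{Decomposition of paths}\label{sub41}
We view $G(x)$ as the total weight of the paths from $e$ to $x$, a step from $y$ to $yg$ having weight $\mu(g)$. For $h\in H$, let $\Sigma(h)$ be the total weight of the paths from $e$ to $h$ which have at least two steps and no intermediate position in $H$. Let $q=\mu|_H+\Sigma$, which is a symmetric function on $H$. The restriction of $G$ to $H$ is
\[
G_H=\sum_{n\geq0}q^n.
\]
Since $\|G\|=1/s$, inequality~\eqref{restrict} shows that
\begin{equation}\label{mass}
m:=1-|q|_1=1/|G_H|_1\geq s.
\end{equation}
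Subtract $c_1$ from $q$ at each $\xi_i^{\pm1}$, and let $\eta_t$ be the law of the compound Poisson process whose jump measure is what remains. Then
\begin{equation}\label{time}
G_H=\int_0^\infty\e^{-mt}\pi_t\eta_t\,dt.
\end{equation}

By a \emph{word} we mean a sequence $g_1h_1g_2\cdots h_{l-1}g_l$, with $l\geq1$, $g_i\notin H$ and $h_i\in H$. Its \emph{subwords} are the words $g_ih_i\cdots g_j$ with $i\leq j$. A word is \emph{admissible} if none of its subwords, itself included, has product in $H$. It is a \emph{loop} if its product lies in $H$ but that of no proper subword does.

Given $a\geq0$ on $H$, assign to a word the weight $\prod\mu'(g_i)\prod a(h_i)$. Let $K[a](x)$ and $L[a](x)$ be the total weights of the admissible words and of the loops with product $x$. The function $K[a]$ vanishes on $H$, and it is symmetric if $a$ is.

\begin{lemma}\label{lem:paths}
We have $G\leq G_H+G_HK[G_H]G_H$ and $\Sigma\leq L[G_H]$.
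\end{lemma}

\begin{proof}
Cut a path at its last visit to $H$. Unless the path ends there, the next step enters a new coset. Cut the path at its last visit to that coset, and continue in this way. The cosets $C_0=H,C_1,\dots,C_l$ so obtained are distinct. The possible portions between the entrance into a coset and the last visit to it, with displacement $h\in H$, have total weight at most $G_H(h)$. The subword $g_i\cdots g_j$ leads from $C_{i-1}$ to $C_j$, so its product is not in $H$. This proves the first inequality.

For a path contributing to $\Sigma$, start the same procedure after the first step. Then $C_0=C_l=H$, and there is no other coincidence among the cosets.
\end{proof}

\subsection{Induction on scales}\label{sub42}
In this subsection we assume in addition that
\begin{equation}\label{boot}
|w_1\cdot\Sigma|_1\leq1.
\end{equation}
Then~\eqref{moment} applies to $\eta_t$.

Let $\ell\geq2$ be a constant to be chosen, and set $R_j=\ell^j$ and $p_j=\pi_{R_j^2/2}$ for $j\geq0$. Split the integral~\eqref{time} as $G_H=\sum_{j\geq0}a_j$, where $a_0$ corresponds to $0\leq t\leq1$ and $a_{j+1}$ to $R_j^2\leq t\leq R_{j+1}^2$. Then
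\[
a_{j+1}=p_jb_jp_j,\qquad b_j=\int_{R_j^2}^{R_{j+1}^2}\e^{-mt}\pi_{t-R_j^2}\eta_t\,dt.
\]
By~\eqref{moment}, with constants independent of $\ell$,
\begin{equation}\label{bj}
N_1(a_0)\lesssim1,\qquad N_{R_{j+1}}(b_j)\lesssim R_{j+1}^2,\qquad|b_j|_1\leq R_{j+1}^2\e^{-mR_j^2}.
\end{equation}
We define
\[
\bar a_j=a_0+\dots+a_j,\qquad K_j=K[\bar a_j],\qquad F_j=p_jK_jp_j,\qquad\varepsilon_j=R_j^2N_{R_j}(F_j).
\]
The number $\varepsilon_j$ measures the interaction between different cosets at scale $R_j$. Observe that $F_j$ vanishes on $H$.

\begin{lemma}\label{lem:rg}
There is $\ell$, depending only on $c_0$ and $C_0$, such that if $\kappa$ is small enough and~\eqref{boot} holds, then
\[
\varepsilon_j\lesssim\kappa R_j^{-1/5}\quad\text{for all }j\geq0,\qquad\text{and}\qquad|w_1\cdot\Sigma|_1\leq\tfrac12.
\]
\end{lemma}

\begin{proof}
Since $K_0\leq\sum_{l\geq0}\mu'(a_0\mu')^l$, we have $N_1(K_0)\leq2\kappa$ for small $\kappa$. Hence $\varepsilon_0\lesssim\kappa$.

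Write $\bar a_{j+1}=\bar a_j+a_{j+1}$ in the weight of a word, and cut the word at the letters which carry $a_{j+1}$. If the word is admissible, or if it is a loop and at least one cut is made, then all the pieces are admissible. Therefore
\begin{equation}\label{recursion}
K_{j+1}\leq K_j+Z_j,\qquad L[\bar a_{j+1}]\leq L[\bar a_j]+Z_j,\qquad Z_j:=\sum_{l\geq1}K_j(a_{j+1}K_j)^l.
\end{equation}
We have $p_jZ_jp_j=\sum_{l\geq1}F_j(b_jF_j)^l$. By~\eqref{bj}, as long as $\ell^2\varepsilon_j$ is smaller than a suitable constant,
\begin{equation}\label{Zj}
N_{R_{j+1}}(p_jZ_jp_j)\lesssim\ell^2\varepsilon_j^2R_j^{-2}.
\end{equation}

Next, $p_{j+1}=p_j\pi_t$ with $t=(R_{j+1}^2-R_j^2)/2$, and $R_{j+1}^2/4\leq t\leq R_{j+1}^2/2$. Thus
\[
F_{j+1}\leq\pi_tF_j\pi_t+\pi_t(p_jZ_jp_j)\pi_t.
\]
Apply Proposition~\ref{prop:dec} to the first term and~\eqref{Zj} to the second. Since $2-\alpha=-1/4$, we get
\[
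\varepsilon_{j+1}\leq C\ell^{-1/4}\varepsilon_j+C\ell^4\varepsilon_j^2,
\]
with $C$ independent of $\ell$ and $j$. Fix $\ell$ so that $C\ell^{-1/4}\leq\frac12\ell^{-1/5}$; from now on constants may depend on $\ell$. If $\kappa$ is small enough, induction gives $\varepsilon_{j+1}\leq\ell^{-1/5}\varepsilon_j$ for all $j$. This is the first assertion.

We turn to $\Sigma$. First, $L[a_0]\leq\sum_{l\geq1}\mu'(a_0\mu')^l$, so that $\sum_Hw_1\cdot L[a_0]\lesssim\kappa^2$. Let $R=R_{j+1}$. We have
\[
w_R(h'hh'')\geq\frac{w_R(h)}{w_R(h')w_R(h'')},\qquad\sum_H\frac{p_j}{w_R}\gtrsim1,
\]
the latter by~\eqref{moment} and Jensen's inequality. Together with~\eqref{restrict} and~\eqref{Zj}, this gives
\[
\sum_Hw_1\cdot Z_j\leq R^\alpha\sum_Hw_R\cdot Z_j\lesssim R^\alpha\sum_Hw_R\cdot(p_jZ_jp_j)\lesssim R_j^{\alpha-2}\varepsilon_j^2.
\]
By Lemma~\ref{lem:paths} and~\eqref{recursion},
\[
|w_1\cdot\Sigma|_1\lesssim\kappa^2+\kappa^2\sum_jR_j^{1/4-2/5}\lesssim\kappa^2,
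\]
which is at most $1/2$ for small $\kappa$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}}
\emph{Step 1: the assumption~\eqref{boot} holds.} Let $\Sigma_z$ be the function $\Sigma$ associated with $z\mu$, and let $\Phi(z)=|w_1\cdot\Sigma_z|_1$. This is a power series in $z$ with nonnegative coefficients. Since $w_1(g_1\cdots g_n)\leq n^\alpha\sum_iw_1(g_i)$, we have
\[
N_1(\mu^n)\leq n^{\alpha+1}N_1(\mu)\|\mu\|^{n-1}.
\]
Hence $\Phi(1)\leq N_1(G)<\infty$ by~\eqref{restrict}, and $\Phi$ is continuous on $[0,1]$.

As $|w_1\cdot z_0\mu|_1\leq1/2$, we have $\Phi(z_0)\leq2\kappa^2\leq1/2$ for small $\kappa$. By Lemma~\ref{lem:rg} applied to $z\mu$, the function $\Phi$ takes no value in $(1/2,1]$ on $[z_0,1]$. Therefore $\Phi(1)\leq1/2$, and Lemma~\ref{lem:rg} applies to $\mu$.

\smallskip

\emph{Step 2: a decomposition of $G$.} Set
\[
G_j=\bar a_j+\bar a_jK_j\bar a_j,\qquad B_j=\delta_e+\bar a_jK_j,\qquad Y_j=\sum_{l\geq0}b_j(F_jb_j)^l.
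\]
By Lemma~\ref{lem:paths}, $G\leq\lim_jG_j$. By~\eqref{bj} and Lemma~\ref{lem:rg}, $\|Y_j\|\lesssim R_j^2\e^{-mR_j^2}$. Cutting again at the letters which carry $a_{j+1}$, we find
\[
G_{j+1}\leq G_j+D_j,\qquad D_j:=B_jp_jY_jp_j\check B_j,\qquad B_{j+1}\leq B_j+B_jp_jY_jp_jK_j.
\]
The last inequality gives
\[
\|B_{j+1}p_j\|\leq\|B_jp_j\|\,(1+\|Y_j\|\|F_j\|)\leq\|B_jp_j\|\,(1+C\varepsilon_j).
\]
Recall that $p_{j+1}=p_j\pi_t$, where $\|\pi_t\|=1$ and $|\pi_t|_2\lesssim R_{j+1}^{-k/2}$. Since $\sum_j\varepsilon_j\lesssim1$, we obtain
\[
\|B_jp_j\|\lesssim1,\qquad|B_jp_j|_2\lesssim R_j^{-k/2}.
\]
Recall also that $(ff')(e)=(f'f)(e)\leq|f|_2|f'|_2$. Writing $D_j=U\,(Y_j\check U)$ with $U=B_jp_j$, we conclude that for every $f\geq0$
\begin{equation}\label{Dj}
\|D_j\|\lesssim R_j^2\e^{-mR_j^2},\qquad(D_jf)(e)\lesssim R_j^{2-k}\e^{-mR_j^2}\|f\|.
\end{equation}
These bounds also hold for $D_{-1}:=G_0$, with $R_{-1}:=1$. Moreover, $G\leq\sum_{j\geq-1}D_j$.

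\smallskip

\emph{Step 3: conclusion.} By~\eqref{Dj},
\[
\frac1s=\|G\|\lesssim\sum_jR_j^2\e^{-mR_j^2}\lesssim\frac1m.
\]
Together with~\eqref{mass}, this proves that $m\asymp s$.

To bound $G^k(e)$, expand $(\sum_jD_j)^k(e)$, and in each term bring a factor with the largest index to the front by a cyclic permutation. Then~\eqref{Dj} gives
\[
G^k(e)\lesssim\sum_jR_j^{2-k}\e^{-mR_j^2}R_j^{2(k-1)}\lesssim m^{-k/2}.
\]

Finally, let $1/m\leq t\leq2/m$. By~\eqref{moment}, $\eta_t$ gives mass at least $1/2$ to a ball of radius $Cm^{-1/2}$ about $e$. By~\eqref{gauss}, $(\pi_t\eta_t)(h)\gtrsim m^{k/2}$ whenever $|h|\leq\Lambda s^{-1/2}$. Integrating over these values of $t$ in~\eqref{time} gives the second estimate in~\eqref{green}. \qed

\section{The local limit problem}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\mu_0$ be the probability measure with mass $3/4$ at $e$ and $1/(8k)$ at each $\xi_i^{\pm1}$. Let $\mu_1$ be any finitely supported symmetric probability measure whose support generates $\Gamma$. Put
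\[
\mu=(1-\varepsilon)\mu_0+\varepsilon\mu_1,\qquad0<\varepsilon\leq1/3.
\]
Since $\mu(e)\geq1/2$, we have $\rho=\|\mu\|\geq1/2$, and the operator $T=1-\mu/\rho$ satisfies $0\leq T\leq1$.

For $0<s\leq1/2$, the function $(1-s)\mu/\rho$ lies between $\mu/2$ and $2\mu$ and has norm $1-s$. It thus satisfies~\eqref{hyp} with $c_0$ and $C_0$ independent of $s$ and $\varepsilon$, provided $\varepsilon$ is small enough. Fix such an $\varepsilon$. The corresponding Green operator is $G=(s+(1-s)T)^{-1}$, so that
\[
(s+T)^{-1}\leq G\leq2(s+T)^{-1}.
\]

Take $s=1/n$ with $n\geq2$. Since $(1-E)^n\lesssim s^k(s+E)^{-k}$ for $0\leq E\leq1$, Theorem~\ref{thm:green} gives
\[
\rho^{-n}\mu^n(e)=\langle(1-T)^n\delta_e,\delta_e\rangle\lesssim s^kG^k(e)\lesssim n^{-k/2}.
\]

For the lower bound, let $f$ be the indicator function of $\{h\in H\colon|h|\leq s^{-1/2}\}$, so that $|f|_1=|f|_2^2\asymp s^{-k/2}$. By~\eqref{green}, $\langle(s+T)^{-1}f,f\rangle\gtrsim s^{-1}|f|_2^2$. Lemma~\ref{lem:spec} then yields $\langle(1-T)^nf,f\rangle\gtrsim|f|_2^2$ for large $n$. As $\mu^n$ is positive definite, it attains its maximum at $e$. Hence
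\[
\rho^n|f|_2^2\lesssim\mu^n(e)\,|f|_1^2,
\]
that is, $\mu^n(e)\gtrsim\rho^nn^{-k/2}$. The remaining values of $n$ are covered by $\mu(e)>0$.
\end{proof}

\section{Periodic metrics}\label{sec6}

Let $o=(\sqrt{-1},\dots,\sqrt{-1})\in\X$, and let $\mathcal D$ be a bounded measurable fundamental domain of $\Gamma$ containing $o$. Given a $\Gamma$-invariant metric on $\X$ and $0<s\leq\lambda_0$, we put
\[
\cK_s(x,y)=\int_1^\infty\e^{(\lambda_0-s)t}P_t^1(x,y)\,dt,\qquad\Omega_s=\bigcup_{h\in H,\ |h|\leq s^{-1/2}}h\mathcal D.
\]
Here $\lambda_0>0$, because the metric is bi-Lipschitz to the symmetric one. The volume of $\Omega_s$ is comparable to $s^{-k/2}$.

The Ricci curvature of such a metric is bounded. The Harnack inequality of Li and Yau~\cite{LY} thus gives $P_t^1(x,y)\lesssim P_{t+1}^1(x',y')$ for $t\geq1$, whenever $d(x,x')$ and $d(y,y')$ stay bounded. Under the same condition, therefore,
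\begin{equation}\label{harnack}
\cK_s(x,y)\asymp\cK_s(x',y')\qquad\text{uniformly in }s.
\end{equation}
In this section we prove the following, where $\cK_s^k$ is the kernel of the $k$-th power of the operator $\cK_s$.

\begin{proposition}\label{prop:metric}
There is a smooth $\Gamma$-invariant metric on $\X$, conformal to the symmetric one, such that for $0<s\leq\lambda_0$
\[
\sup_x\cK_s^k(x,x)\lesssim s^{-k/2},\qquad\quad\cK_s(x,y)\gtrsim s^{k/2-1}\quad\text{if }x,y\in\Omega_s.
\]
\end{proposition}

\subsection{The metric}
Let $M=\Gamma\backslash\X$, and let $\Delta_*$ be the Laplacian of the symmetric metric. In this subsection and the next, integrals and scalar products refer to the symmetric metric.

Choose an embedded bouquet of $k$ loops in $M$, based at the image of $o$ and representing $\xi_1,\dots,\xi_k$. Let $U\subset M$ be a smoothly bounded open regular neighbourhood of it, and let $\widetilde U\subset\X$ be the preimage of $U$. Fix a small ball $B\Subset\widetilde U$ centred at $o$ whose translates are disjoint. Since the image of $\pi_1(U)$ in $\Gamma$ is $H$, the balls $B$ and $gB$ lie in the same component of $\widetilde U$ if and only if $g\in H$.

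Let $\psi\geq0$ be a smooth function on $M$ with zero set $\overline U$. For $N\geq1$, let $E_N$ and $\phi_N>0$ be the first eigenvalue and the $L^2$-normalized first eigenfunction of $\Delta_*+N\psi$ on $M$. We identify functions on $M$ with their lifts to $\X$.

By monotone convergence of forms~\cite{Sim}, as $N\to\infty$ the resolvents of $\Delta_*+N\psi$ converge strongly to the Dirichlet resolvents of $U$ (on $M$) and of $\widetilde U$ (on $\X$), extended by zero. On $M$ they converge in norm, by compactness. Hence $E_N$ increases to the first Dirichlet eigenvalue $E_\infty$ of $U$, and $\phi_N$ converges in $L^2$ to the corresponding eigenfunction $\phi_\infty$. Moreover $\phi_N\leq\e^{E_\infty}\e^{-\Delta_*}\phi_N\lesssim1$.

Our metric is the symmetric one multiplied by $\theta_N=\phi_N^{2/(d-1)}$, with $N$ large. Its volume element is $\theta_N\phi_N^2$ times the symmetric one, and its Laplacian $\Delta$ satisfies
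\begin{equation}\label{conformal}
\theta_N\phi_N(\Delta-\lambda)u=\cS_\lambda(\phi_Nu),\qquad\cS_\lambda:=\Delta_*+N\psi-E_N-\lambda\theta_N.
\end{equation}
Test the inequality $\cS_{\lambda_0}\geq0$ on $\phi_\infty$, restricted to one component of $\widetilde U$ and cut off along large boxes of $H$. This gives
\[
\lambda_0\int_M\theta_N\phi_\infty^2\leq E_\infty-E_N.
\]
The integral has a positive limit, so that
\begin{equation}\label{small}
\lambda_0\|\theta_N\|_\infty\to0\qquad\text{as }N\to\infty.
\end{equation}

\subsection{Discretization}
In this subsection, inequalities between operators are inequalities between their kernels. For large $N$ and $0\leq\delta\leq1/4$, let
\[
\cR_{N,\delta}=(\Delta_*+N\psi+1-E_\infty-\delta)^{-1},
\]
and let $\cR_{\infty,\delta}$ be its limit as $N\to\infty$.

The kernel of the Dirichlet resolvent $(\Delta_*+1)^{-1}$ of $\widetilde U$ is bounded below by some constant $2c^2>0$ on $B\times hB$, for $h\in\{e,\xi_1^{\pm1},\dots,\xi_k^{\pm1}\}$. Put
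\[
v_g=c\one_{gB},\qquad\Pi=\sum_{g\in\Gamma}v_g\otimes v_g.
\]
All the operators $\cR_{N,\delta}$ dominate this Dirichlet resolvent, and hence dominate $\Pi$. So does $(\cS_\lambda+1)^{-1}$ for $0\leq\lambda<\lambda_0$. For such $\lambda$ we define a symmetric function on $\Gamma$ by
\[
\mu_\lambda(g)=\sum_{l\geq0}\big\langle v_e,\big((\cS_\lambda+1)^{-1}-\Pi\big)^lv_g\big\rangle\geq0.
\]
Write each factor of $\sum_{l\geq0}(\cS_\lambda+1)^{-l}=1+\cS_\lambda^{-1}$ as the sum of $\Pi$ and $(\cS_\lambda+1)^{-1}-\Pi$, and expand. This gives the exact identity
\begin{equation}\label{exact}
G_\lambda(g):=\sum_{n\geq0}\mu_\lambda^{*n}(g)=(1+\|v_e\|_2^2)\delta_e(g)+\langle v_e,\cS_\lambda^{-1}v_g\rangle.
\end{equation}

\begin{lemma}\label{lem:disc}
There are $c_0,C_0>0$ such that, given any $\kappa>0$, if $N$ is large enough then $\mu_\lambda$ satisfies~\eqref{hyp} for all $0\leq\lambda<\lambda_0$.
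\end{lemma}

\begin{proof}
The term $l=1$ gives $\mu_\lambda(\xi_i)\geq c^4\mathrm{vol}(B)^2=:c_0$. For $\lambda<\lambda_0$ the operator $\cS_\lambda^{-1}$ is bounded. Hence $\|G_\lambda\|<\infty$ by~\eqref{exact}, and so $\|\mu_\lambda\|<1$.

A $\Gamma$-invariant kernel $Z\geq0$ on $\X$ induces the kernel $Z^M(x,y)=\sum_gZ(x,gy)$ on $M$. The compact self-adjoint operator $\cR_{\infty,0}^M$ has norm one, and its top eigenspace is spanned by $\phi_\infty$. The operator $\cR_{\infty,0}^M-\Pi^M$ has a nonnegative kernel, so its norm is its top eigenvalue. This eigenvalue is smaller than one, because $\Pi^M$ is positive semidefinite and $\Pi^M\phi_\infty\neq0$. By norm convergence, we can fix $N_0$ and $\delta_0\in(0,1/4]$ such that $E_{N_0}\geq E_\infty-1/4$ and
\[
\vartheta:=\|(\cR_{N_0,\delta_0}-\Pi)^M\|<1.
\]

For $N\geq N_0$ define
\[
\mu^{(N)}(g)=\sum_{l\geq0}\langle v_e,(\cR_{N,\delta_0}-\Pi)^lv_g\rangle\leq\mu^{(N_0)}(g).
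\]
We claim that $C_0:=|w_1\cdot\mu^{(N_0)}|_1$ is finite. Let $W$ be the kernel $(1+d(x,y))^\alpha\cR_{N_0,\delta_0}(x,y)$. After conjugation by $\phi_{N_0}$, the operator $\cR_{N_0,\delta_0}$ is the resolvent, at a parameter at least $1/2$, of a Brownian motion on $\X$ with bounded drift. The displacement of this process at time $t$ has $\alpha$-th moment $\lesssim(1+t)^\alpha$. By the Schur test, $W^M$ is therefore bounded on $L^2(M)$. We have $|g|\leq d(o,go)$, and the weight can be distributed among the $l$ factors as in Step 1 of the proof of Theorem~\ref{thm:green}. This gives
\[
C_0\lesssim1+\sum_{l\geq1}l^{\alpha+1}\vartheta^{l-1}\|W^M\|<\infty.
\]

The operators $\cR_{\infty,\delta_0}$ and $\Pi$ preserve the functions supported in any given component of $\widetilde U$. By dominated convergence,
\[
\sum_{\Gamma\setminus H}w_1\cdot\mu^{(N)}\to0\qquad\text{as }N\to\infty.
\]
Finally, by~\eqref{small}, for large $N$ we have $(\cS_\lambda+1)^{-1}\leq\cR_{N,\delta_0}$ for all $0\leq\lambda<\lambda_0$. Hence $\mu_\lambda\leq\mu^{(N)}$, and the lemma follows.
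\end{proof}

\subsection{Proof of Proposition~\ref{prop:metric}}
Take $c_0$ and $C_0$ from Lemma~\ref{lem:disc}, then $\kappa$ from Theorem~\ref{thm:green}, and then fix $N$ large. From now on constants may depend on $N$, and all norms refer to the new metric.

Let $\lambda=\lambda_0-s$. By~\eqref{conformal}, the last term in~\eqref{exact} is comparable to
\[
\int_0^\infty\e^{\lambda t}\langle\e^{-t\Delta}\one_B,\one_{gB}\rangle\,dt.
\]
Since $\one_B\lesssim\e^{-\Delta}\one_B$, this is comparable to the same integral over $t\geq1$. Moreover $\cK_s(o,o)\gtrsim1$. Thus~\eqref{harnack} gives
\[
\cK_s(x,y)\asymp G_\lambda(g^{-1}g'),\qquad x\in g\mathcal D,\quad y\in g'\mathcal D,
\]
uniformly in $s$. In particular,
\[
(1-\|\mu_\lambda\|)^{-1}=\|G_\lambda\|\asymp\|\cK_s\|_{2\to2}=\e^{-s}/s,\qquad\cK_s^k(x,x)\lesssim G_\lambda^{*k}(e).
\]
Both assertions now follow from Theorem~\ref{thm:green}. \qed

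\section{Heat kernel and Poincar\'e inequality}\label{sec7}

In the rest of the paper $\X$ carries the metric of Proposition~\ref{prop:metric}, and $\cA=\Delta^\sigma-\lambda_0^\sigma$.

\begin{proof}[Proof of Theorem~\ref{thmB}\,(i) and (ii)]
Let $\mathsf m_x$ be the local spectral measure of $\Delta-\lambda_0$ at $x$, so that $P_t^1(x,x)=\int\e^{-t(\lambda_0+E)}\,d\mathsf m_x(E)$. By Proposition~\ref{prop:metric},
\[
\int\e^{-k(E+s)}(E+s)^{-k}\,d\mathsf m_x(E)=\cK_s^k(x,x)\lesssim s^{-k/2}.
\]
Hence $\mathsf m_x([0,s])\lesssim s^{k/2}$ for $s\leq\lambda_0$. For $s\geq\lambda_0$ we have $\mathsf m_x([0,s])\lesssim P^1_{1/s}(x,x)\lesssim s^d$. Since $(\lambda_0+E)^\sigma-\lambda_0^\sigma\asymp\min(E,E^\sigma)$, it follows that
\[
P_t^\sigma(x,x)\lesssim t^{-k/2}\e^{-\lambda_0^\sigma t},\qquad t\geq1.
\]
The off-diagonal values are bounded by the supremum of the diagonal ones.

Now let $f=\one_{\Omega_s}$. By Proposition~\ref{prop:metric},
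\[
\langle(\Delta-\lambda_0+s)^{-1}f,f\rangle\geq\langle\cK_sf,f\rangle\gtrsim s^{-1}\|f\|_2^2.
\]
By Lemma~\ref{lem:spec}, for a suitable $C$ the function $\phi=\one_{[0,Cs]}(\Delta-\lambda_0)f$ satisfies
\[
\langle\phi,f\rangle=\|\phi\|_2^2\asymp\|f\|_2^2\asymp s^{-k/2}.
\]
With $s=\lambda_0/t$ we get
\[
s^{-k/2}\lesssim\langle\e^{-t\cA}f,f\rangle\leq\e^{\lambda_0^\sigma t}\,\|f\|_1^2\,\sup_{x,y}P_t^\sigma(x,y).
\]
As $\|f\|_1\asymp s^{-k/2}$, this is the lower bound in (i).

If~\eqref{poincare} holds, it extends by density to the form domain of $\Delta^\sigma$, which contains $\phi$. But
\[
\langle\cA\phi,\phi\rangle\lesssim s^{1-k/2},\qquad\|\phi\|_q\geq\frac{\langle\phi,f\rangle}{\|f\|_{q'}}\gtrsim s^{-k/(2q)}.
\]
Letting $s\to0$ forces $1-k/2\leq-k/q$, that is, $q\geq2k/(k-2)$. This proves (ii).
\end{proof}

\section{The Fujita problem}\label{sec8}

When $\gamma=\gamma^*$, the substitution $v=\e^{\lambda_0^\sigma t}u$ turns~\eqref{heat} into $\partial_tv+\cA v=v^\gamma$. By a \emph{global mild solution} we mean a measurable function $v\geq0$ which is bounded on $[0,T]\times\X$ for every $T$ and satisfies
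\begin{equation}\label{mild}
v(t)=\e^{-t\cA}f+\int_0^t\e^{-(t-r)\cA}v(r)^\gamma\,dr.
\end{equation}
A bounded solution of~\eqref{elliptic} is understood as a time-independent solution of~\eqref{mild}. Notice that $\beta\leq\frac2k\lambda_0^\sigma$ is equivalent to $\gamma^*\leq1+\frac2k$.

\subsection{Global existence}
Suppose $\gamma>1+2/k$. By Theorem~\ref{thmB}(i),
\[
\|\e^{-t\cA}f\|_\infty\lesssim(1+t)^{-k/2}(\|f\|_1+\|f\|_\infty).
\]
Hence, for small $f$, the function
\[
\zeta(t)=\Big(1-(\gamma-1)\int_0^t\|\e^{-r\cA}f\|_\infty^{\gamma-1}\,dr\Big)^{-1/(\gamma-1)}
\]
is well defined and bounded. As observed by Weissler~\cite{Wei} (see also~\cite[Section 5]{BP}), $\zeta(t)\e^{-t\cA}f$ is a supersolution of~\eqref{mild}. The Picard iterates starting from $\e^{-t\cA}f$ stay below it and increase to a global mild solution. This proves the second part of Theorem~\ref{thmA}.

\subsection{Blow-up in finite time}
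We need a lower bound for the resolvent of $\cA$. For $0<\sigma<1$ and $x>\lambda>0$, Cauchy's formula gives
\[
\frac1{x^\sigma-\lambda^\sigma}=\frac{\lambda^{1-\sigma}}{\sigma(x-\lambda)}+\frac{\sin\pi\sigma}{\pi}\int_0^\infty\frac{r^\sigma}{|r^\sigma\e^{i\pi\sigma}-\lambda^\sigma|^2}\,\frac{dr}{x+r}.
\]
Let $0<s\leq\lambda_0/2$, $\lambda=\lambda_0-s$ and $s'=\lambda_0^\sigma-\lambda^\sigma$, so that $s'\asymp s$. The resolvents $(\Delta+r)^{-1}$ have positive kernels. Hence, for all $\sigma\in(0,1]$, the kernel of $(\cA+s')^{-1}=(\Delta^\sigma-\lambda^\sigma)^{-1}$ satisfies
\begin{equation}\label{reslow}
(\cA+s')^{-1}(x,y)\gtrsim\cK_s(x,y).
\end{equation}

Let $v$ be a global mild solution, for any $\gamma>1$, and put
\[
V_s=s'\int_0^\infty\e^{-s't}v(t)\,dt,\qquad W_s=\int_0^\infty\e^{-s't}v(t)^\gamma\,dt.
\]
By~\eqref{mild}, Tonelli's theorem and Jensen's inequality,
\begin{equation}\label{laplace}
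V_s=s'(\cA+s')^{-1}(f+W_s),\qquad s'W_s\geq V_s^\gamma.
\end{equation}

\begin{lemma}\label{lem:finite}
The function $V_s$ is finite almost everywhere.
\end{lemma}

\begin{proof}
Fix $t$ and $x$, and let $y(r)=\big(\e^{-(1-r)\cA}v(t+r)\big)(x)$ for $0\leq r\leq1$. The kernel of $\e^{-(1-r)\cA}$ has total mass at most $\e^{\lambda_0^\sigma}$. By~\eqref{mild} and Jensen's inequality, $y'\geq cy^\gamma$ with $c$ independent of $t$ and $x$. Since $y$ is bounded on $[0,1]$, it follows that $y(0)\leq C$. Thus $\e^{-\cA}v(t)\leq C$ for all $t$, whence $\e^{-\cA}V_s\leq C$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thmA}]
Suppose that $\gamma\leq1+2/k$, $f\not\equiv0$, and that a global mild solution exists. Let $I_s=\int_{\Omega_s}W_s$. By~\eqref{laplace},~\eqref{reslow},~\eqref{harnack} and Proposition~\ref{prop:metric},
\[
V_s\gtrsim s^{k/2}(1+I_s)\qquad\text{on }\Omega_s,
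\]
with a constant which depends on $f$ but not on $s$. In particular $I_s<\infty$, by Lemma~\ref{lem:finite}.

For small $s$, the shell $\Omega_s\setminus\Omega_{4s}$ has volume comparable to $s^{-k/2}$. The inequality in~\eqref{laplace} then gives
\begin{equation}\label{shell}
I_s\geq\int_{\Omega_s\setminus\Omega_{4s}}W_s\gtrsim s^{k(\gamma-1)/2-1}(1+I_s)^\gamma\gtrsim(1+I_s)^\gamma.
\end{equation}
Hence $I_s$ stays bounded as $s\to0$. By monotone convergence, $v^\gamma$ is integrable on $(0,\infty)\times\bigcup_s\Omega_s$. On the other hand,~\eqref{shell} shows that the integral of $v^\gamma$ over $(0,\infty)\times(\Omega_s\setminus\Omega_{4s})$ is bounded below by a positive constant for all small $s$. These sets are disjoint for $s=4^{-j}$, which is a contradiction.
\end{proof}

\subsection{The elliptic equation}

\begin{proof}[Proof of Theorem~\ref{thmB}\,(iii)]
For a bounded time-independent solution $v$, we have $V_s=v$ and $s'W_s=v^\gamma$. Let $J_s=\int_{\Omega_s}v^\gamma$. By~\eqref{laplace},~\eqref{reslow} and Proposition~\ref{prop:metric}, $v\gtrsim s^{k/2-1}J_s$ on $\Omega_s$. Therefore
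\[
J_s\gtrsim s^{\gamma(k/2-1)-k/2}J_s^\gamma.
\]
If $\gamma<k/(k-2)$, the exponent of $s$ is negative, so that $J_s\to0$ as $s\to0$. Since $J_s$ does not decrease as $s$ decreases, $J_s=0$. But a nontrivial solution is positive everywhere by~\eqref{laplace}. Hence $v=0$.
\end{proof}

\section{Other lattices}\label{sec9}

Sections~\ref{sec3}--\ref{sec5} use the lattice only through Lemma~\ref{lem:flat}. Theorem~\ref{thmC} therefore holds for any finitely generated group which has a length function, a subgroup $H\cong\mathbb Z^k$ with $k\geq5$, and a map $\tau$ as in that lemma. The measures we found are not exceptional: the conditions~\eqref{hyp} allow arbitrary small symmetric perturbations with a given finite support.

The restriction $k\geq5$ enters through the inequalities $2<\alpha<k/2$, and it is the same threshold as in Cartwright's examples. Our method says nothing about lattices of rank two, three or four. For lattices in simple groups such as $SL_n(\R)$, a substitute for Proposition~\ref{prop:dec} would be needed. We also do not know whether some finitely supported walk on $\Gamma$ has the exponent $3d/2$, or whether the metric of Theorem~\ref{thmA} can be chosen with nonpositive curvature.

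\begin{thebibliography}{99}

\bibitem{AJ} J.-Ph. Anker and L. Ji, \emph{Heat kernel and Green function estimates on noncompact symmetric spaces}, Geom. Funct. Anal. \textbf{9} (1999), 1035--1091.

\bibitem{BPT} C. Bandle, M. A. Pozio and A. Tesei, \emph{The Fujita exponent for the Cauchy problem in the hyperbolic space}, J. Differential Equations \textbf{251} (2011), 2143--2163.

\bibitem{Bou} P. Bougerol, \emph{Th\'eor\`eme central limite local sur certains groupes de Lie}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{14} (1981), 403--432.

\bibitem{BK} J. Bricmont and A. Kupiainen, \emph{Random walks in asymmetric random environments}, Comm. Math. Phys. \textbf{142} (1991), 345--420.

\bibitem{BP} T. Bruno and E. Papageorgiou, \emph{Blow-up exponents and a semilinear elliptic equation for the fractional Laplacian on hyperbolic spaces}, arXiv preprint, September 2025.

\bibitem{CG} E. Candellero and L. A. Gilch, \emph{Phase transitions for random walk asymptotics on free products of groups}, Random Structures Algorithms \textbf{40} (2012), 150--181.

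\bibitem{Car} D. I. Cartwright, \emph{Some examples of random walks on free products of discrete groups}, Ann. Mat. Pura Appl. \textbf{151} (1988), 1--15.

\bibitem{CGM} M. Cowling, S. Giulini and S. Meda, \emph{$L^p$--$L^q$ estimates for functions of the Laplace--Beltrami operator on noncompact symmetric spaces. II}, J. Lie Theory \textbf{5} (1995), 1--14.

\bibitem{Dus} M. Dussaule, \emph{Local limit theorems in relatively hyperbolic groups I: rough estimates}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 1926--1966.

\bibitem{Fuj} H. Fujita, \emph{On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$}, J. Fac. Sci. Univ. Tokyo Sect. I \textbf{13} (1966), 109--124.

\bibitem{Gou} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. \textbf{27} (2014), 893--928.

\bibitem{GL} S. Gou\"ezel and S. P. Lalley, \emph{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

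\bibitem{LaLi} G. F. Lawler and V. Limic, \emph{Random walk: a modern introduction}, Cambridge University Press, 2010.

\bibitem{LL} F. Ledrappier and S. Lim, \emph{Local limit theorem in negative curvature}, Duke Math. J. \textbf{170} (2021), 1585--1681.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths and covering spaces}, J. Differential Geom. \textbf{19} (1984), 299--323.

\bibitem{MP} G. Meglioli and F. Punzo, \emph{Semigroup criteria for blow-up and global existence of semilinear heat equations on metric measure spaces}, arXiv:2610.01588.

\bibitem{Num} E. Nummelin, \emph{A splitting technique for Harris recurrent Markov chains}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 309--318.

\bibitem{Sim} B. Simon, \emph{A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal. \textbf{28} (1978), 377--385.

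\bibitem{Sla} G. Slade, \emph{The lace expansion and its applications}, Lecture Notes in Math. 1879, Springer, 2006.

\bibitem{Vig} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\bibitem{WY} Z. Wang and J. Yin, \emph{A note on semilinear heat equation in hyperbolic space}, J. Differential Equations \textbf{256} (2014), 1151--1156.

\bibitem{Wei} F. B. Weissler, \emph{Existence and non-existence of global solutions for a semilinear heat equation}, Israel J. Math. \textbf{38} (1981), 29--40.

\end{thebibliography}

\end{document}
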